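# Every real number λ ≥ 1 is a Hilbert–Kunz multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every prime characteristic, every real number $\lambda\ge 1$ is the Hilbert–Kunz multiplicity of a strongly $F$-regular hypersurface, and every real number in $[0,1]$ is the $F$-signature of a hypersurface. The proof computes exactly the effect of an infinite sequence of $\mathfrak m$-adic perturbations. We also prove that Hilbert–Kunz multiplicity is $\mathfrak m$-adically continuous without reducedness, equidimensionality or $F$-finiteness hypotheses, answering a question of Cox-Steib.

## 1. Introduction

Let $(R,\mathfrak m)$ be a Noetherian local ring of dimension $d$ and characteristic $p>0$. The letters $q,Q$ denote powers of $p$. The Hilbert–Kunz multiplicity
$$e_{HK}(R)=\lim_{q\to\infty}q^{-d}\ell(R/\mathfrak m^{[q]})$$
lies in $[1,\infty)$ [M1], and the $F$-signature $s(R)$ lies in $[0,1]$ [HL, Tu]. Which real numbers occur?

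**Previous results.** Brenner [Br] found an irrational Hilbert–Kunz multiplicity. Das, Landsittel and Pham [DLP] found an ideal with transcendental multiplicity over any uncountable algebraically closed field of odd characteristic. Truong [Tr] proved Monsky's nodal cubic conjecture [M2] and obtained a hypersurface over $\mathbb F_2$ with transcendental $e_{HK}$ and $s$.

These examples come from algebras of finite type over fields. Such algebras give only countably many Hilbert–Kunz multiplicities, because their defining data descend to finitely generated fields. To our knowledge, it was not known whether uncountably many values occur. We determine both sets of values.

**Theorem A.** *Let $p$ be any prime.*

1. *For every real $\lambda>1$ there is a strongly $F$-regular hypersurface $R=\mathbb F_p[[x_1,\dots,x_n]]/(F)$ with $e_{HK}(R)=\lambda$.*
2. *For every real $\sigma\in(0,1)$ there is such a hypersurface, of multiplicity two, with $s(R)=\sigma$.*

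Regular rings and the node supply the endpoints. So in each characteristic the two sets of values are exactly $[1,\infty)$ and $[0,1]$. The dimension in Theorem A must grow as $\lambda\to1$, by [BE].

The construction starts from an explicit family. For a sequence $\varepsilon=(\varepsilon_l)_{l\ge3}$ of zeros and ones, put
$$\zeta=1+\sum_{l\ge2}p^{2l}+\sum_{l\ge3}(1-\varepsilon_l)p^{2l-1}\in\mathbb Z_p,\qquad \beta=1+\pi,\qquad \gamma=\frac{\beta^\zeta-\beta}{\beta^\zeta-1}\in\mathbb F_p[[\pi]].$$
With $x=(x_1x_2)^p$ and $y=y_1y_2$, define
$$h_\varepsilon=(x-y)(x-\beta y)(x-\gamma y)\in\mathbb F_p[[\pi,x_1,x_2,y_1,y_2]].$$
Write $e(f)$ for the Hilbert–Kunz multiplicity of the hypersurface defined by a power series $f$.

**Theorem B.**

1. *The colength of $(h_\varepsilon)+\mathfrak m^{[q]}$ minus that of $(h_0)+\mathfrak m^{[q]}$ equals $4p(p-1)q\,\varepsilon_l$ if $q=p^{2l}$ with $l\ge3$. It is zero for all other $q$.*
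2. *The six-dimensional hypersurfaces $F_\varepsilon=u^pv+uv^p+h_\varepsilon$ satisfy*
$$e(F_\varepsilon)=e(F_0)+4p(p-1)(p^2-1)\sum_{l\ge3}\varepsilon_l\,p^{-10l}.$$
3. *Every sufficiently large real number is the Hilbert–Kunz multiplicity of a six-dimensional hypersurface (not necessarily a domain).*

In particular, the perturbations of $F_0$ of any given order take continuum many multiplicities.

Polstra and Smirnov [PS] proved that $e_{HK}$ varies continuously under perturbation of a parameter ideal in an $F$-finite Cohen–Macaulay ring, provided the quotient is analytically reduced. Cox-Steib [CS] extended this to ideals $I$ in $F$-finite rings with $\dim H_1(I;R)<\dim R/I$, provided $\widehat R/I\widehat R$ is equidimensional and generically reduced. He asked whether these last two hypotheses can be dropped. They can.

**Theorem C.** *Let $(R,\mathfrak m)$ be any Noetherian local ring of characteristic $p$. Let $I=(f_1,\dots,f_c)\subseteq\mathfrak m$, let $J$ be $\mathfrak m$-primary, and let $\delta>0$. There is an $N$ with the following property. If $I'=(f_1',\dots,f_c')$ with $f_i'\equiv f_i \bmod \mathfrak m^N$, and $R/I'$ has the same dimension and Hilbert–Samuel multiplicity as $R/I$, then*
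$$|e_{HK}(J,R/I')-e_{HK}(J,R/I)|<\delta .$$

If the $f_i$ are minimal generators and $\dim H_1(I;R)<\dim R/I$, the condition on $R/I'$ is automatic for large $N$ [CS, Theorem A.1 and §3.2]. Theorem C also settles Núñez-Betancourt's question on continuity for arbitrary hypersurfaces [PS, Question 1.1].

Sections 2–5 prove Theorems A and B. They use the Jordan block calculus of Han–Monsky [HM] and Monsky–Teixeira [MT], and Monsky's idea [M2] that adding variables turns finer colength data into a multiplicity. Section 6 proves Theorem C and is independent of them.

## 2. Jordan blocks

In Sections 2–5, $k=\mathbb F_p$, and a *series* is a nonzero element of the maximal ideal of some $k[[x_1,\dots,x_n]]$. Sums and products of series are taken in **disjoint variables** unless stated otherwise.

Let $\delta_a=k[T]/(T^a)$, the *block* of size $a$. On a tensor product over $k$, let $T$ act as $T\otimes1+1\otimes T$. Then $\delta_a\otimes\delta_b$ has $\min(a,b)$ blocks. The next facts are standard [HM].

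**Lemma 2.1.**

(a) *If $b\le Q$ and $sQ\le a\le(s+1)Q$ for an integer $s\ge0$, then all blocks of $\delta_a\otimes\delta_b$ have size in $[sQ,(s+1)Q]$. In particular $\delta_Q\otimes\delta_b=b\,\delta_Q$.*

(b) *If $a,b\le Q\le a+b$, then $\delta_a\otimes\delta_b\cong(a+b-Q)\delta_Q\oplus(\delta_{Q-a}\otimes\delta_{Q-b})$.*

*Proof.* (a) On $k[X,Y]/(X^a,Y^b)$ we have $T^Q=X^Q$. So $T^{(s+1)Q}=0$, and the cokernel of $T^{sQ}$ has dimension $sQb$. There are at most $b$ blocks, so each has size at least $sQ$.

(b) Tensor $0\to\delta_{Q-a}\to\delta_Q\to\delta_a\to0$ with $\delta_b$. By Schanuel's lemma over $k[T]/(T^Q)$, replacing $a$ by $Q-a$ replaces each nonfree block $\delta_c$ by $\delta_{Q-c}$. Do this in both factors and count dimensions. ∎

For a series $f$ in $n$ variables, let $V_f(q)=k[[x]]/\mathfrak m^{[q]}$, with $T$ acting as $f$. Thus $V_{f+g}(q)=V_f(q)\otimes V_g(q)$. Following [MT, BST], put
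$$\rho_f(a/q)=q^{-n}\dim f^aV_f(q).$$
This is well defined by flatness of Frobenius.

The second difference of $a\mapsto\dim f^aV_f(q)$ counts the blocks of size $a$. So $\rho_f$ is convex and nonincreasing, $\rho_f(0)=1$, and $\rho_f(t)=0$ for $t\ge1$. Also $q(1-\rho_f(1/q))\to e(f)$. Hence $\rho_f$ extends to a continuous convex function on $[0,\infty)$, and $\rho_f(t)\le(1-t)_+$.

The second derivative $\mu_f$ of $\rho_f$ is a positive measure on $(0,1]$ of mass $e(f)$, and
$$\rho_f(t)=\int(u-t)_+\,d\mu_f(u).$$
In particular $\nu_f=t\,\mu_f$ is a probability measure.

Let $\mu_{f,q}$ place mass $q^{1-n}$ at $a/q$ for each block $\delta_a$ of $V_f(q)$. Then $\mu_{f,q}\to\mu_f$ weakly on $[0,1]$. Indeed, the integrals of $1$ and of $(u-t)_+$, for $t\in\mathbb Z[1/p]\cap[0,1]$, converge, and these functions span a dense subspace of $C[0,1]$. The measure $t\,\mu_{f,q}$ records the proportion of $\dim V_f(q)$ lying in blocks of each size.

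We will use the following rules, where $x$ is a variable:
$$\rho_x(t)=(1-t)_+,\qquad \rho_{fg}=\rho_f\rho_g,\qquad \rho_{f^r}(t)=\rho_f(rt),$$
$$e(f+g)=e(g)-\int\rho_f\,d\mu_g. \tag{1}$$
The first three are immediate. For (1), the cokernel of $T$ on $V_f(q)\otimes\delta_a$ has dimension $q^n(1-\rho_f(a/q))$. Sum over the blocks of $V_g(q)$ and let $q\to\infty$. Integral formulas of this kind also appear in [Me].

## 3. Proof of Theorem B(1)

Assume $q\ge p$ and put $A=k[\pi]/(\pi^q)$. For $0\neq\xi\in\mathbb Z_p$ we have $\operatorname{ord}_\pi(\beta^\xi-1)=p^{v_p(\xi)}$. Hence $\operatorname{ord}_\pi\gamma=p^4-1$ for every $\varepsilon$.

On $k[y_1,y_2]/(y_1^q,y_2^q)$, the rank of $y^b$ is $(q-b)_+^2$. So $y$ has two blocks of each size $b<q$ and one of size $q$. Likewise $x$ has $2p^2$ blocks of each size $a<q/p$ and $p^2$ of size $q/p$. The colength we want is therefore the sum, with these multiplicities, of the dimensions of
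$$B(a,b)=A[x,y]/(x^a,y^b,c),\qquad c=(x-y)(x-\beta y)(x-\gamma y)=\sum_{i=0}^3c_ix^iy^{3-i}.$$
Here $c_3=1$, $c_1$ is a unit, and $c_0\in\pi A$.

**Step 1: only one graded piece can have dimension depending on $\varepsilon$.** The degree $n$ piece $B(a,b)_n$ is generated by the $x^iy^{n-i}$ with $i_0\le i\le i_1$, where
$$i_0=\max(0,n-b+1),\qquad i_1=\min(n,a-1).$$
Assume $i_0\le i_1$, and put $u=\min(3,i_0)$ and $v=\min(3,n-i_1)$. A presentation matrix is $(c_{i-j})$, with rows $i_0\le i\le i_1$ and columns $i_0-u\le j\le i_1-3+v$.

- If $u=3$ or $v=0$, the diagonal $i-j=3$ meets every row or every column. It gives a unitriangular maximal square submatrix.
- If $u\ge1$ and $v\ge2$, or if $u\le1$ and $v\le2$, the diagonal $i-j=1$ meets every row or every column. It gives a maximal square submatrix that is triangular and invertible modulo $\pi$.

In these cases $B(a,b)_n$ is free over $A$, of rank independent of $\varepsilon$. Two cases remain.

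If $(u,v)=(0,3)$, then $B(a,b)_n\cong A[X]/(X^a,c(X,1))\cong A/(\gamma^a)$. Its dimension is independent of $\varepsilon$.

If $(u,v)=(2,1)$, then $n=a=b+1$ and $B(a,b)_n\cong A/(\theta_a)$. Here $\theta_a$ is the coefficient of $X^2$ in the remainder of $X^a$ modulo $c(X,1)$. Since $\theta_2=1$, we may include all $a\ge2$.

**Step 2: the order of $\theta_a$.** The element $\theta_a$ is the second divided difference of $X^a$ at $1,\beta,\gamma$:
$$\pi\theta_a=\frac{\beta^a-\gamma^a}{\beta-\gamma}-\frac{1-\gamma^a}{1-\gamma}.$$
The definition of $\gamma$ gives $(\beta-\gamma)/(1-\gamma)=\beta^\zeta$. Therefore
$$\pi(\beta-\gamma)\theta_a=(\beta^a-\beta^\zeta)+\gamma^a(\beta^\zeta-1).$$
Put $w(a)=v_p(a-\zeta)$, which is finite because $\zeta$ has infinitely many nonzero digits. The two terms on the right have orders $p^{w(a)}$ and $a(p^4-1)+1$.

For $a\ge2$ the first order is smaller. This is clear if $w(a)\le4$. If $w(a)\ge5$, then $a$ has the same digits as $\zeta$ in positions below $w(a)$. Since $\zeta$ has digit $1$ in every even position $\ge4$, we get $a\ge p^{w(a)-2}$, which suffices. Thus
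$$\operatorname{ord}_\pi\theta_a=p^{w(a)}-1 .$$

**Step 3: summation.** Multiples of $p$ have $w(a)=0$, so $a=q/p$ contributes nothing. Up to a term independent of $\varepsilon$, the colength is
$$4p^2\sum_{a=2}^{q/p-1}\min\big(q,\;p^{w(a)}-1\big).$$
Write $q=p^i$. If $i\le5$, then $w(a)=v_p(a-1)$ throughout the sum, so the sum is independent of $\varepsilon$.

Let $i\ge6$. The sum runs over all residues modulo $p^{i-1}$ except $0$ and $1$, and $w(0)=0$, $w(1)=4$. So the number of terms with any given value $w(a)<i-1$ is independent of $\varepsilon$.

Exactly one term has $w(a)\ge i-1$, namely the truncation of $\zeta$. For this term, $w(a)$ is the first position $\ge i-1$ at which $\zeta$ has a nonzero digit. This position is $i-1$ if $i$ is odd, and $i-1+\varepsilon_l$ if $i=2l$. In the latter case the colength changes by $4p^2(q-q/p)\varepsilon_l$. ∎

Put $\kappa=4p(p-1)$. We have shown that
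$$\rho_{h_\varepsilon}(p^{-2l})=\rho_{h_0}(p^{-2l})-\kappa\,p^{-8l}\varepsilon_l\qquad(l\ge3), \tag{2}$$
and that all other values $\rho_{h_\varepsilon}(p^{-i})$ are independent of $\varepsilon$.

## 4. From Hilbert–Kunz functions to multiplicities

Formula (1) involves the whole function $\rho_f$, whereas (2) controls only the values at powers of $1/p$. We now attach to any series $h$ another series whose entire $\rho$-function is determined by the numbers $\rho_h(p^{-i})$.

For a power $P>1$ of $p$ and $j\ge1$, put
$$I_j=[P^{-j-1},P^{-j}],\qquad b_j(t)=(Pt-P^{-j})(P^{-j}-t),\qquad \tau_j=\frac{1-P^{-j}}{P-1}.$$
The function $b_j$ is positive inside $I_j$ and vanishes at its endpoints.

**Proposition 4.1.** *Let $z$ be a series, or let $z=1$ with $\rho_z\equiv1$. Let $x,y$ be new variables and $G=x^Py+z\,xy^P$. Then $\rho_G(t)=0$ for $t\ge1/P$, and*
$$\rho_G(t)=(1-t)(1-Pt)+b_j(t)\,\rho_z(\tau_j)\qquad(t\in I_j).$$

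*Proof.* The first claim holds because $G\in(x^P,y^P)$.

For the second, let $q$ be a large power of $P$ and $Q=q/P^j$. Let $b$ be an integer with $Q/P<b<Q$ and $b\equiv1\pmod{P-1}$. By continuity it suffices to treat $t=b/q$. Define integers
$$a=\frac{q-b}{P-1},\qquad m=\frac{q-Q}{P-1},\qquad r=a-m=\frac{Q-b}{P-1}.$$
Then $Q\mid m$ and $0<r<Q/P<b<Q\le m$.

Put $X=x^{P-1}$, $Y=y^{P-1}$ and $V=V_z(q)$, with $V=k$ if $z=1$. Then $G^b=(xy)^b(X+zY)^b$. The image of $(xy)^b$ on $k[x,y]/(x^q,y^q)$ is free of rank $(P-1)^2$ over $k[X,Y]/(X^a,Y^a)$. Hence
$$\operatorname{rank}G^b=(P-1)^2\Big(a^2\dim V-\dim\big(E\otimes_{k[T]}V[Y]/(Y^a)\big)\Big),$$
where $T$ acts on $V[Y]/(Y^a)$ as $zY$, and
$$E=k[X,T]/(X^a,(X+T)^b)\cong\delta_a\otimes\delta_b .$$

By Lemma 2.1(a), all $b$ blocks of $E$ have size at least $m$. Since $T^Q=-X^Q$ on $E$, we have $T^mE=X^mE\cong\delta_r\otimes\delta_b$. By Lemma 2.1(a) again, its $r$ blocks have size at least $Q/P>r$. So $E$ has $b-r$ blocks of size $m$ and $r$ blocks of size greater than $a$.

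A block $\delta_c$ contributes $a\dim V-(a-c)_+\dim z^cV$ to the dimension of the tensor product. Thus
$$\begin{aligned}\operatorname{rank}G^b&=(P-1)^2\big(a(a-b)\dim V+(b-r)r\dim z^mV\big)\\&=(q-b)(q-Pb)\dim V+(Pb-Q)(Q-b)\dim z^mV.\end{aligned}$$
Divide by $q^2\dim V$ and note that $m/q=\tau_j$. ∎

**Proof of Theorem B(2) and (3).** Take $P=p$ and $z=1$. On $I_j$,
$$\rho_G(t)=1-p^{-2j}-(p+1)(1-p^{-j})t.$$
So $\mu_G$ consists of atoms of mass $(p^2-1)p^{-j}$ at the points $p^{-j}$, $j\ge1$. By (1), every series $h$ satisfies
$$e(u^pv+uv^p+h)=(p^2-1)\sum_{j\ge1}p^{-j}\big(1-\rho_h(p^{-j})\big).$$
Together with (2), this proves B(2).

By the associativity formula, $e$ is additive on products of series in the *same* seven variables. Products of $p^{10}-1$ series $F_\varepsilon$ therefore realize arbitrary base $p^{10}$ digits in all positions $l\ge3$. Their multiplicities fill an interval $[A,B]$ with $0<A<B$. Further products give every interval $[rA,rB]$, $r\ge1$, and these cover a half-line. ∎

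**From now until the end of Section 5, $P=p^2$.**

**Lemma 4.2.** *Let $h$ be a series, $w$ a new variable, and $z=(w^{p+1}+h)^{p-1}$. Then*
$$1-\rho_z(\tau_j)=\sum_{i=1}^{2j}\Big((p-1)p^{-i}+(-1)^iP^{-j}\Big)\big(1-\rho_h(p^{-i})\big).$$

*Proof.* Let $q=P^j$ and $m=(q-1)/(p+1)$. Then $\rho_z(\tau_j)=\rho_{w^{p+1}+h}(m/q)$. So the left side equals
$$\frac{\dim\big(E_j\otimes_{k[T]}V_h(q)\big)}{q\dim V_h(q)},\qquad E_j=k[w,T]/\big(w^q,(w^{p+1}+T)^m\big).$$
Since $q=(p+1)m+1$, we have $E_j\cong\delta_m\otimes(p\,\delta_m\oplus\delta_{m+1})$.

Put $Q=q/p$, $Q'=q/p^2$ and $a=Q-m=(Q+1)/(p+1)$. Then
$$m+1\le Q\le2m,\qquad a\le Q'\le2a-1,\qquad Q'-a=\frac{Q'-1}{p+1}.$$
Applying Lemma 2.1(b) first with $Q$ and then with $Q'$ gives
$$\begin{aligned}E_j&\cong(q-Q-1)\delta_Q\oplus\big(\delta_a\otimes(p\,\delta_a\oplus\delta_{a-1})\big)\\&\cong(q-Q-1)\delta_Q\oplus(Q-Q'+1)\delta_{Q'}\oplus E_{j-1},\end{aligned}$$
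where $E_0=0$. By induction, $E_j$ consists of $(p-1)q/p^i+(-1)^i$ blocks of size $q/p^i$ for each $1\le i\le2j$. The formula follows. ∎

## 5. Proof of Theorem A

Call a polynomial *elementary* if it is built from variables by sums and products in disjoint variables. We use elementary polynomials to approximate the target value, and the series $h_\varepsilon$ to remove the error exactly.

Let $M_{N,r}$ be the sum of $r$ squarefree monomials of degree $N$ in disjoint variables.

**Lemma 5.1.**

(a) *For fixed $N$, $\rho_{M_{N,r}}\to1-t$ uniformly on $[0,1]$ as $r\to\infty$.*

(b) *For any finite positive measure $\omega$ on $(0,1]$, the numbers $\int\rho_M\,d\omega$ with $M$ elementary are dense in $[0,\int(1-t)\,d\omega]$.*

*Proof.* (a) The module $V_{x_1\cdots x_N}(q)$ has a block $\delta_q$. By Lemma 2.1(a), the proportion of $\dim V_{M_{N,r}}(q)$ in blocks of size less than $q$ is at most $(1-q^{1-N})^r$. So $\rho_{M_{N,r}}(a/q)\to1-a/q$. Monotonicity in $t$ makes the convergence uniform.

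(b) Write $M_{N,r+1}=M+X$ with $M=M_{N,r}$. Since $(M+X)^a-M^a$ is a multiple of $X$,
$$|\rho_{M+X}(a/q)-\rho_M(a/q)|\le\rho_X(1/q)=(1-1/q)^N.$$
By convexity, any $\rho_f$ varies by at most $1/(a+1)$ on $[a/q,(a+1)/q]$. Hence, for $t>0$ and every $q$,
$$\sup_{r\ge1}|\rho_{M_{N,r+1}}(t)-\rho_{M_{N,r}}(t)|\le(1-1/q)^N+\frac1{qt}.$$
So the left side tends to $0$ as $N\to\infty$, as does $\rho_{M_{N,1}}(t)=(1-t)^N$.

By dominated convergence, for large $N$ the sequence $r\mapsto\int\rho_{M_{N,r}}\,d\omega$ starts arbitrarily near $0$ and has arbitrarily small steps. By (a), it converges to $\int(1-t)\,d\omega$. ∎

**Lemma 5.2.** *Let $g=x_1\cdots x_N+u_1M_1+\dots+u_rM_r$, where $N\ge2$, the $u_i$ are variables, and the $M_i$ are series. For $\xi=p^{-j}\le1/3$, the mass $\mu_g([2\xi,3\xi])$ has a positive lower bound depending only on $N,r,\xi$.*

*Proof.* For any series $f$ we have $\nu_f([0,\xi))=1-\rho_f(\xi)+\xi\rho_f'(\xi^-)$. Apply this to $\rho_{u_iM_i}=(1-t)\psi$, where $\psi=\rho_{M_i}$. Convexity gives $-\xi\psi'(\xi^-)\le1-\psi(\xi)$. So
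$$\nu_{u_iM_i}([0,\xi))=1-\psi(\xi)+\xi(1-\xi)\psi'(\xi^-)\ge\xi(1-\psi(\xi))\ge\xi^2 .$$
By Lemma 2.1(a), tensoring a block of size in $[2\xi q,3\xi q]$ with blocks of size less than $\xi q$ produces only sizes in $[2\xi q,3\xi q]$. Weak convergence, applied to a closed set on the left and open sets on the right, now gives
$$\nu_g([2\xi,3\xi])\ge\nu_{x_1\cdots x_N}\big((2\xi,3\xi)\big)\,\xi^{2r}.$$
Finally $\mu_g\ge\nu_g$, and $\mu_{x_1\cdots x_N}=N(N-1)(1-t)^{N-2}dt$. ∎

We use the following theorem of Monsky and Teixeira [MT, §4]. Call $f$ *strongly rational* if the functions $t\mapsto\rho_f((t+b)/q)$ on $[0,1]$, for all $q$ and all integers $0\le b<q$, span a finite-dimensional space. Then sums and products of strongly rational series in disjoint variables are strongly rational. In particular, elementary polynomials are strongly rational.

**Lemma 5.3.** *Let $g$ be elementary. Put $W_j=\int_{I_j}b_j\,d\mu_g$ and $T_l=\sum_{j\ge l}W_j$. If all $T_l$ are positive, there is a constant $C$ with $T_l\le C\,T_{l+1}$ for all $l\ge1$.*

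*Proof.* Let $\psi_j(t)=\rho_g(P^{-j}t)$ on $[0,1]$. Integration by parts gives
$$W_j=P^{-j}\Big((P-1)\big(\psi_j(1/P)+\psi_j(1)\big)-2P\int_{1/P}^1\psi_j(t)\,dt\Big).$$
The $\psi_j$ span a finite-dimensional space, and each is obtained from the previous one by the same linear operator. So $(W_j)$ satisfies a linear recurrence with constant coefficients, and hence so does $(T_l)$.

Solving the recurrence for its lowest term gives $T_l=\sum_{i=1}^rc_iT_{l+i}$ for all large $l$. As $(T_l)$ is nonincreasing, $T_l\le(\sum|c_i|)T_{l+1}$ for large $l$. Positivity handles the finitely many remaining $l$. ∎

**Proposition 5.4.** *Let $g$ be elementary, and suppose $\mu_g$ gives positive mass to the interior of every $I_j$. Put*
$$\eta(g)=\int_{(0,1/P]}(1-t)^2(1-Pt)\,d\mu_g .$$
*For every real $\theta\in(0,\eta(g))$ there is a series $f$ with $e(g+f)=e(g)-\theta$.*

*Proof.* **The family.** Let $K\ge1$, to be chosen below. Let $\mathbf n=(n_l)_{l\ge3}$ be a sequence in $\{0,\dots,K\}$. For $1\le i\le K$, set $\varepsilon^i_l=1$ if $i\le n_l$ and $\varepsilon^i_l=0$ otherwise. Define
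$$H_{\mathbf n}=h_{\varepsilon^1}\cdots h_{\varepsilon^K},\qquad G_{\mathbf n}=x^Py+(w^{p+1}+H_{\mathbf n})^{p-1}xy^P,$$
where the $K$ factors use disjoint variables and $x,y,w$ are new. For elementary $M$, put
$$\Psi(\mathbf n,M)=\int\rho_{G_{\mathbf n}}\rho_M\,d\mu_g .$$
By (1), $e(g+G_{\mathbf n}M)=e(g)-\Psi(\mathbf n,M)$. So we must solve $\Psi(\mathbf n,M)=\theta$.

Put $R_l=\rho_{h_0}(P^{-l})$, so that $R_l\le1$ and $R_l\to1$. By (2),
$$\rho_{H_{\mathbf n}}(P^{-l})=R_l^K-D_l(n_l),\qquad\text{where}\quad D_l(n)=R_l^K-R_l^{K-n}(R_l-\kappa P^{-4l})^n .$$
All other values $\rho_{H_{\mathbf n}}(p^{-i})$ are independent of $\mathbf n$. Proposition 4.1 and Lemma 4.2 give the exact formula
$$\Psi(\mathbf n,M)=\Psi(\mathbf 0,M)-\sum_{l\ge3}w_l(M)\,D_l(n_l), \tag{3}$$
where
$$w_l(M)=\sum_{j\ge l}\big((p-1)P^{-l}+P^{-j}\big)\int_{I_j}b_j\,\rho_M\,d\mu_g .$$

**The constants.** Let $T_l$ and $C$ be as in Lemma 5.3. Choose, in this order:

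- $\alpha\in(0,1)$ with $\mu_g((0,\alpha])+\alpha\,e(g)<\theta$;
- an integer $K\ge2pCP^5/\alpha$;
- $l_0\ge3$ such that $P^{-l}\le\alpha$ and $R_l-\kappa P^{-4l}\ge2^{-1/K}$ for all $l\ge l_0$.

Set $d_l=\tfrac12K\alpha\kappa P^{-5l}T_l$. These numbers are positive, tend to zero, and do not depend on $M$.

**The choice of $M$.** By Proposition 4.1, $\int(1-t)\rho_{G_{\mathbf 0}}\,d\mu_g\ge\eta(g)>\theta$. Lemma 5.1(b) therefore gives an elementary $M$ with
$$\theta<\Psi(\mathbf 0,M)<\theta+d_{l_0}.$$
In particular $\int\rho_M\,d\mu_g>\theta$. By the choice of $\alpha$, this forces $\rho_M\ge\alpha$ on $[0,\alpha]$. So for $l\ge l_0$ and $0\le n<K$,
$$\alpha P^{-l}T_l\le w_l(M)\le pP^{-l}T_l,\qquad \tfrac12\kappa P^{-4l}\le D_l(n+1)-D_l(n)\le\kappa P^{-4l}.$$
Thus the increasing sequence $w_l(M)D_l(n)$, $0\le n\le K$, starts at $0$ and ends at or above $d_l$. By the choice of $K$, its steps are at most
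$$p\kappa P^{-5l}T_l\le d_{l+1}.$$

**The choice of $\mathbf n$.** Put $n_l=0$ for $l<l_0$, and $r_{l_0}=\Psi(\mathbf 0,M)-\theta\in[0,d_{l_0}]$. Given $r_l\in[0,d_l]$, the bounds just proved let us choose $n_l$ so that
$$r_{l+1}=r_l-w_l(M)D_l(n_l)\in[0,d_{l+1}].$$
Since $d_l\to0$, formula (3) gives $\Psi(\mathbf n,M)=\theta$. ∎

**Proof of Theorem A(1).** Let $\lambda>1$. Choose an integer $N>\lambda$, with $N=2$ if $\lambda<2$. Put
$$X_n=x_1\cdots x_N+u_1v_1+\dots+u_nv_n .$$
Then $e(X_0)=N$. By (1) and Lemma 5.1(a), $e(X_n)\to\int t\,d\mu_{X_0}=1$. Fix $n$ with $e(X_{n+1})\le\lambda<e(X_n)$.

For elementary $M$, put $g_M=X_n+uM$. By (1),
$$e(g_M)=e(X_n)-\int(1-t)\rho_M\,d\mu_{X_n}.$$
By Lemma 5.1(b), these values are dense in $[e(X_{n+1}),e(X_n)]$.

Since $P\ge4$, the interval $[2P^{-j-1},3P^{-j-1}]$ lies in the interior of $I_j$. By Lemma 5.2, every $g_M$ satisfies the hypothesis of Proposition 5.4. The case $j=1$ also gives $\eta(g_M)\ge\eta_0$ for some $\eta_0>0$ independent of $M$.

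Choose $M$ with $\lambda<e(g_M)<\lambda+\eta_0$. Proposition 5.4 gives a series $F=g_M+f$ with $e(F)=\lambda$.

Let $R$ be the hypersurface defined by $F$. Write $F=x_1\cdots x_N+F'$, where $F'\ne0$ involves only the other variables. Glassbrenner's criterion [G] says that $R$ is strongly $F$-regular if there is an element $c$, in no minimal prime of $R$, such that $R_c$ is regular and $cF^{q-1}\notin\mathfrak m^{[q]}$ in the power series ring for some $q$.

Take $c=\partial F/\partial x_1=x_2\cdots x_N$. Then $R_c$ is regular, and no $x_i$ divides $F$. The terms of the binomial expansion of $cF^{q-1}$ involve distinct monomials in $x_1,\dots,x_N$. One of them is $-c\,(x_1\cdots x_N)^{q-2}F'$, which is not in $\mathfrak m^{[q]}$ for large $q$. So $R$ is strongly $F$-regular. ∎

**Proof of Theorem A(2).** Apply the construction to $\lambda=2-\sigma$, so that $N=2$. Let $J\subset R$ be generated by $x_1-x_2$ and all variables other than $x_1,x_2$. Then $J$ is a parameter ideal and $R/J\cong k[x]/(x^2)$, so $J:\mathfrak m=\mathfrak m$.

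For a parameter ideal in a Gorenstein ring, $s(R)=e_{HK}(J)-e_{HK}(J:\mathfrak m)$ [HL, proof of Theorem 11]. Hence $s(R)=2-\lambda=\sigma$. ∎

## 6. Proof of Theorem C

As in [PS, CS], continuity follows from uniform convergence of Hilbert–Kunz functions. Their estimates use discriminants, which vanish when the ring is not generically reduced. We instead compare $q$-th powers of commuting matrices with $q$-th powers of their eigenvalues.

Fix $r,n\ge1$. Let $C'$ be the commutative $\mathbb F_p$-algebra generated by $c^{\pm1}$, the entries of $r\times r$ matrices $Y_1,\dots,Y_n$, and elements $\chi_{ij}$ for $1\le i\le r$, $1\le j\le n$. The relations are that the $Y_j$ commute and that, identically in $U_0,\dots,U_n$,
$$\det\Big(U_0-\sum_jU_jY_j\Big)=\prod_i\Big(U_0-\sum_jU_j\chi_{ij}\Big). \tag{4}$$
Let $C\subseteq C'$ be the subring generated by $c$, the $\chi_{ij}$, and the entries of the $cY_j$. It is Noetherian, and $C[1/c]=C'$. By Cayley–Hamilton, $Z_{j,q}=c^rY_j^q$ has entries in $C$ for every $q$. Put $D_j=\operatorname{diag}(\chi_{1j},\dots,\chi_{rj})$.

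A *representation* is a finite-dimensional vector space $V$, over any field of characteristic $p$, with a linear action of $C$. Define
$$\Delta_q(V)=\dim\Big(V^r\Big/\sum_jZ_{j,q}V^r\Big)-\dim\Big(V^r\Big/\sum_jD_j^qV^r\Big).$$

**Lemma 6.1.** *For every $\delta>0$ there are $K$ and $q_0$ such that*
$$|\Delta_q(V)|\le\delta\dim V+K\dim(V/cV)$$
*for all $q\ge q_0$ and all representations $V$.*

*Proof.* We prove this for representations killed by an ideal $\mathfrak a\subseteq C$, by Noetherian induction on $\mathfrak a$. The unit ideal is trivial. Otherwise, let $\mathfrak p$ be a minimal prime of $\mathfrak a$.

**Step 1.** There are $s\notin\mathfrak p$, $K_1$ and $q_1$ such that, for $q\ge q_1$ and $\mathfrak aV=0$,
$$|\Delta_q(V)|\le K_1\big(\dim V/sV+\dim V/cV\big). \tag{5}$$

If $c\in\mathfrak p$, then $sc^m\in\mathfrak a$ for some $m$ and some $s\notin\mathfrak p$. So $\dim V\le\dim V/sV+m\dim V/cV$. Since $|\Delta_q(V)|\le r\dim V$, this gives (5).

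If $c\notin\mathfrak p$, the $Y_j$ act on $\Lambda^r$, where $\Lambda=(C/\mathfrak a)_{\mathfrak p}$ is Artinian local. The Artinian ring $\Lambda[Y_1,\dots,Y_n]$ is a product of local rings. So $\Lambda^r$ is a direct sum of joint generalized eigenspaces, each free over $\Lambda$.

By (4), the joint eigenvalues over the residue field, counted with multiplicity, are the residues of the vectors $(\chi_{ij})_j$. On the summand belonging to index $i$, each $Y_j-\chi_{ij}$ is nilpotent, so $Y_j^q=\chi_{ij}^q$ there for all large $q$. Hence some $U\in GL_r(\Lambda)$ satisfies $Y_j^qU=UD_j^q$ for all $j$ and all $q\ge q_1$.

The kernel of $C/\mathfrak a\to\Lambda$ is killed by a single element outside $\mathfrak p$. After rescaling $U$, we may therefore assume that it has entries in $C$ and that
$$Z_{j,q}U\equiv c^rUD_j^q\pmod{\mathfrak a}\qquad\text{for all } j \text{ and all } q\ge q_1.$$
Let $s=\det U\notin\mathfrak p$. On $V^r$, the corank of $U$ is at most $r\dim V/sV$, and that of $c^r$ is at most $r^2\dim V/cV$. Comparing the sums of the images of the two sides gives (5).

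**Step 2.** Fix $L\ge1$ and put $V_i=\ker(s^{2^i}\colon V\to V)$. Some $i$ with $0\le i<L$ has $\dim V_{i+1}/V_i\le(\dim V)/L$. Put $V'=V/s^{2^i}V$ and $V''=V/V_i$.

The natural map $V\to V'\oplus V''$ has source and target of equal dimension, and its kernel is isomorphic to $V_{i+1}/V_i$. So its kernel and cokernel have dimension at most $(\dim V)/L$. Each term of $\Delta_q$ is the dimension of the cokernel of an $r\times nr$ matrix. The snake lemma therefore gives
$$|\Delta_q(V)|\le|\Delta_q(V')|+|\Delta_q(V'')|+4nr(\dim V)/L.$$
Moreover $\dim V''/sV''=\dim\ker(s|_{V''})\le(\dim V)/L$.

Choose $L$ with $(K_1+4nr)/L\le\delta/2$. Apply (5) to $V''$. Apply the induction hypothesis, with $\delta/2$, to $V'$, which is killed by $\mathfrak a+(s^{2^L})\supsetneq\mathfrak a$. Since $V'$ and $V''$ are quotients of $V$, the lemma follows. ∎

**Proposition 6.2.** *Let $A=\Bbbk[[x_1,\dots,x_d]]$, with $d\ge1$ and $\Bbbk$ an infinite field of characteristic $p$. Let $S$ be a local $A$-algebra with residue field $\Bbbk$, generated by $m$ elements as an $A$-module. Suppose $cS\subseteq L$, where $L\subseteq S$ is a free $A$-submodule of rank $r\ge1$ and $0\ne c\in A$ has order at most $o$. Let $J=(y_1,\dots,y_n)$ be a proper ideal containing $\mathfrak m_A^{[Q]}S$.*

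*Then $q^{-d}\ell(S/J^{[q]})\to e_{HK}(J)$, uniformly over all such data with fixed $p,d,m,r,o,n,Q$.*

*Proof.* Put $\mathfrak n=\mathfrak m_A^{[Qq]}$ and
$$M_q=L\Big/\Big(\mathfrak nL+\sum_jc^ry_j^qL\Big).$$
Weierstrass preparation, after a linear change of coordinates, gives $\ell(A/(c,\mathfrak n))\le o(Qq)^{d-1}$.

Inclusion induces a map $M_q\to S/J^{[q]}$, and multiplication by $c^{r+1}$ induces a map back. Both cokernels have at most $m$ generators and are killed by $(c^{r+1},\mathfrak n)$. Hence
$$|\ell(S/J^{[q]})-\ell(M_q)|\le m(r+1)\,o\,(Qq)^{d-1}. \tag{6}$$

Choose a finite extension $E$ of $\operatorname{Frac}A$ over which the action of $S$ on $S\otimes_AE=L\otimes_AE$ is triangularizable. Let $\chi_1,\dots,\chi_r\colon S\to E$ be the diagonal characters. Let $B\subseteq E$ be a finite $A$-algebra with fraction field $E$ that contains all $\chi_i(S)$. Put $b=\operatorname{rank}_AB$.

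Send $c$ to $c$, $Y_j$ to the matrix of $y_j$ in a basis of $L$, and $\chi_{ij}$ to $\chi_i(y_j)$. This defines a homomorphism $\phi\colon C\to B$. For a power $q'$ of $p$, make $V=B/\mathfrak n^{[q']}B$ a representation over $\Bbbk$ by letting $a\in C$ act as $\phi(a)^{q'}$.

Keep $q$ fixed and let $q'\to\infty$. Let $F^*$ denote pullback along the $q'$-th power map of $A$. For any $A$-module $M$ of finite length,
$$\dim_\Bbbk(B\otimes_AF^*M)=b\,q'^d\,\ell(M)+O(q'^{d-1}).$$
This holds because $F^*$ multiplies lengths by $q'^d$, and there are maps between $B$ and $A^b$ in both directions with torsion cokernels. Taking $M=A/\mathfrak n$, $A/(c,\mathfrak n)$ and $M_q$ computes $\dim V$, $\dim V/cV$ and the first term of $\Delta_q(V)$, respectively.

The second term of $\Delta_q(V)$ is $\ell(W/J^{[qq']}W)$, where $W=B^r$ and $S$ acts on the $i$-th factor through $\chi_i$. After tensoring with $\operatorname{Frac}A$, the $S$-modules $W$ and $S^b$ have the same composition factors. By the associativity formula, this term is asymptotic to $b(qq')^de_{HK}(J)$.

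Divide the inequality of Lemma 6.1 by $b(qq')^d$ and let $q'\to\infty$. For $q\ge q_0$ we get
$$|q^{-d}\ell(M_q)-e_{HK}(J)|\le\delta Q^d+K\,o\,Q^{d-1}/q .$$
The constants $K,q_0$ depend only on $p,r,n,\delta$. Together with (6), this proves the proposition. ∎

**Proof of Theorem C.** Passing to the completion of $R[X]_{\mathfrak mR[X]}$, we may assume $R$ is complete with infinite coefficient field $\Bbbk$. By Nakayama's lemma, if $I+\mathfrak b$ is $\mathfrak m$-primary, then
$$I'+\mathfrak b=I+\mathfrak b\quad\text{for } N\gg0. \tag{7}$$
Put $S=R/I$, $S'=R/I'$ and $d=\dim S$. If $d=0$, then (7) gives $I'=I$. Assume $d\ge1$.

As in [CS], choose $x_1,\dots,x_d\in R$ generating a reduction of $\mathfrak mS$, and put $A=\Bbbk[[x_1,\dots,x_d]]$. For $N\gg0$ these elements also generate a reduction of $\mathfrak mS'$, by Nakayama's lemma. So $S$ and $S'$ are finite over $A$, and by (7) they have the same number of generators. They have the same rank $r$, since their dimensions and Hilbert–Samuel multiplicities agree.

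Choose $r$ elements of $R$ giving a basis of $S\otimes_A\operatorname{Frac}A$. Let $L\subseteq S$ and $L'\subseteq S'$ be their $A$-spans. The Fitting ideal $\operatorname{Fitt}_0(S/L)\subseteq A$ contains a nonzero element, of order $o$ say.

By (7), $S/L$ and $S'/L'$ agree modulo $\mathfrak m_A^{o+1}$ for $N\gg0$. Fitting ideals commute with base change, so $\operatorname{Fitt}_0(S'/L')$ also contains an element of order $o$. This element kills $S'/L'$. Since $S'$ has rank $r$, the module $L'$ is free of rank $r$.

Thus Proposition 6.2 applies to $S$ and to all the $S'$ with the same numerical data. Fix $q$ such that, for each of these rings, the normalized colength of $J^{[q]}$ differs from its limit by less than $\delta/2$. Increase $N$ so that $I'+J^{[q]}=I+J^{[q]}$. The two colengths then coincide, and the theorem follows. ∎
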